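\documentclass[twoside,12pt]{article}
\usepackage{a4wide,amsmath,amsthm,amssymb,mathptmx}

\theoremstyle{plain}
\newtheorem{Theorem}{\sc Theorem}[section]
\newtheorem{Corollary}[Theorem]{\sc Corollary}
\newtheorem{Proposition}[Theorem]{\sc Proposition}
\newtheorem{Lemma}[Theorem]{\sc Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Spec}{\operatorname{Spec}}
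\newcommand{\Proj}{\operatorname{Proj}}

\begin{document}

\title{On polarized endomorphisms in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the structure of polarized endomorphisms, separable or
not, of smooth non-uniruled projective varieties whose characteristic
is large in terms of their dimension and degree. After a finite
\'etale cover the variety is smoothly fibred in abelian varieties over
a base defined over a finite field, and an iterate of the endomorphism
acts on the base as the Frobenius map. We also show that the
assumption on the characteristic cannot be dropped.
\end{abstract}

\section*{Introduction}

An endomorphism $f$ of a projective variety $X$ is called polarized if
$f^*H\equiv qH$ for some ample divisor $H$ and some integer $q>1$.
N. Fakhruddin proved in \cite{Fa} that a complex projective manifold of
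non-negative Kodaira dimension with such an endomorphism is an \'etale
quotient of an abelian variety. The same holds for all non-uniruled
manifolds (see \cite{NZ}). The proof starts from the ramification
formula, which forces $f$ to be \'etale. In positive characteristic
this formula does not apply to inseparable maps and the theorem is
false: every projective variety defined over a finite field has a
polarized endomorphism, namely its Frobenius map. The problem is then
to decide if abelian varieties and Frobenius maps account for all
non-uniruled examples.

Most of the earlier work in positive characteristic assumes that $f$ is
separable. P. Cascini, S. Meng and D.-Q. Zhang \cite{CMZ} studied the
canonical divisor and the equivariant minimal model program for such
maps. A. Rai \cite[Theorem 4.4]{Ra} obtained Fakhruddin's conclusion
when $f$ is separable, the Kodaira dimension is non-negative and the
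fundamental group is virtually abelian. T. Kawakami and B. Totaro
\cite{KT} treated endomorphisms of degree prime to the characteristic.
For inseparable maps, the closest result known to us is the
description by R. Pink and D. Roessler \cite{PR} of subvarieties of
semiabelian varieties that are invariant under an isogeny. There the
group is given in advance. Z. Chatzidakis and E. Hrushovski \cite{CH}
gave descent criteria for dynamical systems in terms of boundedness of
orbits.

In this paper we solve the problem for smooth varieties of any
dimension, provided that the characteristic is large. Our main result
(Theorem \ref{main}) says the following. \emph{Let $X$ be a smooth
non-uniruled projective variety of dimension $n$ and degree $d$ in
characteristic $p>p_0(n,d)$. Then every polarized endomorphism of $X$
lifts to a finite \'etale cover which is smoothly fibred in abelian
varieties over a variety $Y$ defined over a finite field, and an
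iterate of the lift induces the Frobenius map of $Y$.} The bound does
not depend on the endomorphism. Note that taking $p$ large does not
make the endomorphism separable. In fact, $q$ is a power of $p$
unless $Y$ is a point.

As a corollary, if $X$ is in addition of general type, or has a
non-zero Chern number, or has finite fundamental group, then it admits
a polarized endomorphism if and only if it is defined over a finite
field. In these cases every polarized endomorphism has an iterate
which is a Frobenius map.

Our bound $p_0(n,d)$ is not effective. Some bound is necessary, as in
every positive characteristic there is a surface for which the
conclusion fails. We do not decide here whether a weaker statement,
allowing inseparable covers, holds in all characteristics.

An inseparable endomorphism usually does not lift to characteristic
zero, so we lift only the variety. Over the complex numbers we show
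that an \'etale cover of a non-uniruled manifold is an abelian scheme
over a manifold $Y$ whose tangent bundle has no Hermitian flat
subbundles. This rests on the work of J. V. Pereira and F. Touzet
\cite{PT} on flat foliations, and it is a biregular counterpart of a
theorem of J. Koll\'ar \cite[Theorem 6.3]{Ko}. Then we find many curves
on which $T_Y$ has negative quotients. Here we combine the method of
A. H\"oring and T. Peternell \cite{HP} with the holonomy groups of
V. Balaji and J. Koll\'ar \cite{BK}. These curves survive reduction
modulo $p$. Using them we prove that the maps to $Y$ obtained from the
iterates of $f$ have bounded degrees once they are divided by the
largest possible power of the Frobenius morphism. The theorem follows
from this boundedness. For the link between endomorphisms and
positivity of the tangent sheaf in characteristic zero see \cite{MZ}.

\medskip

The paper is organized as follows. Section 1 lists the results that we
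quote. Sections 2 and 3 deal with complex manifolds, with and without
flat subbundles in the tangent bundle. In Section 4 we transfer their
conclusions to large characteristic. Section 5 contains the proof of
the main theorem, and in Section 6 we give two examples showing its
limits.

\subsection{Notation and conventions}

Varieties are irreducible and defined over an algebraically closed
field $k$. By $\PP(V)$ we mean the space of rank one quotients of $V$,
and $\equiv$ stands for numerical equivalence. A complex vector bundle
is \emph{Hermitian flat} if it comes from a unitary representation of
the fundamental group.

In characteristic $p$ we write $F$ for the absolute Frobenius
morphism. If $Y=Y_0\otimes_{\FF_Q}k$ with $Q=p^e$, then the
\emph{Frobenius map} of $Y$ is the $k$-morphism
$\Fr_Q=F^e_{Y_0}\times\mathrm{id}$. Endomorphisms are always
$k$-morphisms, but a few auxiliary maps are only morphisms of schemes.
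They still have differentials, since $\Omega_{X/k}=\Omega_{X/\FF_p}$.

\section{Preliminaries}

Here we state two theorems on complex manifolds and prove a standard
descent lemma.

\subsection{Subsheaves of the tangent bundle}

\begin{Theorem}\label{known}
Let $X$ be a non-uniruled complex projective manifold and let
$V\subset T_X$ be a saturated subsheaf.
\begin{enumerate}
\item The class $-c_1(V)$ is pseudo-effective.
\item If $c_1(V)\equiv0$ then $V$ is integrable and it is a direct
summand of $T_X$.
\item If $V$ is a Hermitian flat subbundle then the Zariski closure of
its leaf through a very general point is a finite \'etale quotient of
an abelian variety.
\end{enumerate}
\end{Theorem}

By \cite{BDPP} the divisor $K_X$ is pseudo-effective. Then 1 is proved
in \cite{CP} and 2 in \cite[Section 5]{LPT}. Part 3 is due to
\cite{PT}. It also follows from \cite[Theorem 1.1]{DPPT}, where the
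closure of a leaf is shown to be a finite \'etale quotient of an
equivariant compactification of an abelian Lie group. Such a
compactification is either uniruled or an abelian variety.

\subsection{Holonomy groups}

\begin{Theorem}\label{holonomy}
\textup{(\cite[Theorem 1 and Section 2]{BK})}
Let $V$ be a stable vector bundle of rank $r$ and degree zero on a
polarized complex projective manifold. Then the structure group of $V$
reduces to a reductive subgroup $G\subset\GL_r$ with the following
property. For a very general complete intersection curve $C$ of large
degree, $V|_C$ comes from an irreducible unitary representation whose
image has Zariski closure conjugate to $G$.
\end{Theorem}

The restriction of this reduction to $C$ is flat. Indeed, $\GL_r/G$ is
affine, so the reduction is given by a section of a vector bundle
associated to $V$, and holomorphic sections of Hermitian flat bundles
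on $C$ are flat.

\subsection{Descent to finite fields}

\begin{Lemma}\label{descent}
Let $f$ be an endomorphism of a smooth projective variety $Y$ in
characteristic $p$ such that $f^*A\equiv QA$, where $A$ is ample and
$Q=p^e>1$. If $f=g\circ F^e$ for some morphism of schemes $g$, then $Y$
has a model over $\FF_Q$ for which $f=\Fr_Q$.
\end{Lemma}

\begin{proof}
Comparing degrees we see that $g$ is finite and birational, so it is
an automorphism. Its inverse $\tau$ acts on $k$ by $a\mapsto a^Q$. On
the points of the abelian variety $\Pic^0(Y)_{\rm red}$ the map
$\tau^*$ is a relative Frobenius morphism followed by an isomorphism.
Hence $\tau^*-1$ is \'etale and in particular surjective. Since
$\tau^*A\equiv A$, after replacing $A$ by a multiple and twisting by an
element of $\Pic^0(Y)$ we can assume that
$\tau^*\cO_Y(A)\simeq\cO_Y(A)$.

Now $\tau$ induces a $Q$-linear automorphism of the graded ring
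$R=\bigoplus_m H^0(Y,\cO_Y(mA))$. By Lang's theorem
$R=R^\tau\otimes_{\FF_Q}k$. We set $Y_0=\Proj R^\tau$. Rational
functions on $Y_0$ are fixed by $g^*$, so $f^*$ raises them to the
power $Q$.
\end{proof}

\section{Flat subbundles and abelian schemes}

In this section we work over $\CC$, and we show that flat subbundles
of the tangent bundle give rise to abelian schemes. We use the theorem
of the fixed part, the semisimplicity theorem and the description of
abelian schemes by variations of Hodge structure (see \cite[4.1.2,
4.2.6 and 4.4.3]{De}).

\begin{Theorem}\label{flat}
Let $X$ be a non-uniruled complex projective manifold. If $T_X$ has a
non-zero Hermitian flat subbundle $V$, then some finite \'etale cover
of $X$ is an abelian scheme of positive relative dimension over a
projective manifold.
\end{Theorem}

\begin{proof}
We first construct an abelian scheme $\cA$ over $X$ itself and a
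morphism $\mu:\cA\to X$. The cover will be the restriction of $\mu$
over a suitable submanifold.

\medskip
\emph{Step 1. Construction over an open subset.}
Let us call a subvariety of $X$ \emph{good} if it is the Zariski
closure of a leaf of $V$ and a finite \'etale quotient of an abelian
variety. On this abelian variety $V$ becomes a degree zero subbundle of
the trivial tangent bundle, so it is invariant under translations.
Therefore every leaf in a good subvariety is Zariski dense in it.

By Theorem \ref{known} a very general point lies on a good subvariety.
So there is an irreducible closed subset $B$ of the Chow variety in
which good subvarieties are dense and whose members cover $X$. All
members of $B$ are unions of leaves and they have the same degree. A
member which meets a good member must contain it, and so the two are
equal. Thus the universal family maps birationally to $X$, and by
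Zariski's main theorem this map is an isomorphism over each good
member. Shrinking $B$ we get a dense open subset $X^0\subset X$ and a
smooth projective morphism $X^0\to B$, some of whose fibres are good.

The fundamental group of a fibre contains the lattice of translations
as a characteristic subgroup of finite index. For $x\in X^0$ let
$\mu_x:(\cA_x,0)\to(X,x)$ be the corresponding pointed cover of the
fibre through $x$. These covers form a finite \'etale cover $\cA^0$ of
$X^0\times_BX^0$. The first projection $a:\cA^0\to X^0$ is smooth and
projective, it has a section, and one of its fibres is an abelian
variety. Hence it is an abelian scheme. Its relative dimension $g$ is
positive. We denote the second projection by $\mu$.

The differential of $\mu$ along the zero section gives an inclusion
$j:V|_{X^0}\to\Lie\cA^0$. The Hermitian flat bundle $\mu^*V$ is
holomorphically trivial on the fibres of $a$, so it has no monodromy
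along them. Therefore there is a flat isomorphism
\begin{equation}\label{iso}
a^*V\simeq\mu^*V
\end{equation}
equal to the identity on the zero section. It agrees with the map
induced by $d\mu$, because both are constant along the fibres.

\medskip
\emph{Step 2. Extension of the abelian scheme.}
Let us fix an ample line bundle $L$ on $X$ and a K\"ahler form
$\omega\in c_1(L)$. The groups $H_1(\cA_x,\QQ)$ form a variation of
Hodge structure $\HH$ on $X^0$, polarized by $\mu^*L$. The Hodge metric
on $\Lie\cA^0\simeq\HH^{-1,0}$ has seminegative curvature. If $(v_i)$
is a local flat unitary frame of $V$, then $\sum|j(v_i)|^2$ is
therefore a well defined plurisubharmonic function on $X^0$. It is
bounded: the Hodge metric at $x$ is the average of $\mu_x^*\omega$
under translations, and (\ref{iso}) takes unit vectors to unit
vectors. As $X$ is compact, this function is constant.

By the Bochner formula each $j(v_i)$ is parallel for the Chern
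connection and is killed by the second fundamental form of
$\HH^{-1,0}\subset\HH_\CC$. So it is flat for the Gauss--Manin
connection, and we can regard $V$ as a local subsystem of $\HH_\CC$ of
type $(-1,0)$. Looking at a point of a good fibre we see that no proper
rational subvariation of $\HH$ contains $V$ in its complexification.

Let $N$ be the kernel of the surjection $\pi_1(X^0)\to\pi_1(X)$. The
invariants $\HH^N$ form a sum of isotypic components of the semisimple
local system $\HH$, and hence a subvariation. Since $N$ acts trivially
on $V$, we have $\HH^N=\HH$. By \cite[Corollaire 4.2]{Gr} the scheme
$\cA^0$ extends to an abelian scheme $a:\cA\to X$. The inclusions of
$V$ in $\HH_\CC$ and in $\Lie\cA$ extend as well.

\begin{Lemma}\label{dense}
The subgroup $\exp V_x$ is Zariski dense in $\cA_x$ for every $x\in X$.
\end{Lemma}

\begin{proof}
Let $W\subset\HH$ be the smallest rational subspace whose
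complexification contains $V$. It is a local subsystem, so it is the
image of a flat projector $u\in\End\HH$. The space $\End\HH$ of flat
endomorphisms has a Hodge structure which does not depend on the base
point. Let $E$ be its smallest Hodge substructure containing $u$. Then
$E\cdot\HH$ is a subvariation containing $W$, so it equals $\HH$.

An abelian subvariety containing $\exp V_x$ corresponds to a Hodge
substructure $W'\subset\HH_x$ containing $W_x$. The flat endomorphisms
mapping $\HH_x$ into $W'$ form a Hodge substructure. It contains $u$
and hence $E$. So $W'=\HH_x$.
\end{proof}

\emph{Step 3. Extension of $\mu$.}
A local flat section $v$ of $V$ extends to a bounded, and hence
complete, holomorphic vector field on the universal cover of $X$. Its
flow at time one defines a local biholomorphism $\Phi_v$ of $X$. The
section also defines the translation $t_v$ of $\cA$ by $\exp v$.
Suppose that $\mu$ is holomorphic near a point $b\in\cA$. Then
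(\ref{iso}) takes $v$ to a flat section $v'$ defined near $\mu(b)$, and
near $b$ we have
\begin{equation}\label{flow}
\mu\circ t_v=\Phi_{v'}\circ\mu.
\end{equation}
Over $X^0$ this follows by integrating (\ref{iso}) along the fibres.
The right hand side then shows that $\mu$ is holomorphic near $t_v(b)$.
The same holds after base change to a disc $\Delta\to X$ which maps
$\Delta-\{0\}$ into $X^0$.

Let us take such a disc, with centre mapped to $x$. The indeterminacy
locus of $\cA_\Delta\dashrightarrow X$ has codimension at least two, so
it is a proper closed subset of $\cA_x$. It is invariant under
$\exp V_x$, so by Lemma \ref{dense} it is empty. We get a morphism
$\mu_x:\cA_x\to X$. By continuity $\mu_x(\exp v)=\Phi_v(x)$ for
$v\in V_x$. Using the lemma again we see that $\mu_x$ does not depend
on the disc.

Every point of the closure of the graph of $\mu$ is the centre of a
disc whose other points lie over $X^0$. So this closure maps
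bijectively onto $\cA$, and by Zariski's main theorem $\mu:\cA\to X$ is
a morphism.

\medskip
\emph{Step 4. Choice of a transversal.}
Let $\lambda:\cA\to\cA^\vee$ be the polarization defined by $\mu^*L$
and let $s$ be the section of $\cA^\vee$ given by
$$s(x)=\mu_x^*L\otimes[-1]^*\mu_x^*L^{-1}.$$
For $x\in X^0$ and $b\in\cA_x$, moving the origin identifies
$\cA_{\mu(b)}$ with $\cA_x$ and $\mu_{\mu(b)}$ with $\mu_x(b+\cdot)$.
The resulting isomorphism $\mu^*\cA\simeq a^*\cA$ of abelian schemes
over $\cA^0$ extends over the normal variety $\cA$. Under this
isomorphism
$$s(\mu_x(b))=s(x)+2\lambda(b)$$
for $x\in X^0$, and hence for all $x$. The right hand side is a
surjective \'etale function of $b\in\cA_x$. Therefore the scheme
$s^{-1}(0)$ is non-empty and smooth of codimension $g$. If $Y$ is one
of its components, then
$$T_yX=T_yY\oplus d\mu_y(\Lie\cA_y)\qquad\hbox{for all }y\in Y.$$
Thus $\mu:\cA|_Y\to X$ is \'etale along the zero section. By
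(\ref{flow}) its critical locus meets each fibre $\cA_y$ in a closed
subset invariant under $\exp V_y$. By Lemma \ref{dense} this subset is
empty. So $\cA|_Y\to X$ is a finite \'etale cover.
\end{proof}

\begin{Corollary}\label{minimal}
Every non-uniruled complex projective manifold $X$ has a finite \'etale
cover $X'$ which is an abelian scheme over a non-uniruled projective
manifold $Y$ such that $T_Y$ has no non-zero Hermitian flat subbundles.
\end{Corollary}

\begin{proof}
Among all abelian schemes $X'\to Y$ with $X'$ finite \'etale over $X$
we choose one with $\dim Y$ minimal (relative dimension zero is
allowed). Abelian schemes over $\PP^1$ are constant, so $Y$ is not
uniruled.

Suppose that $T_Y$ has a non-zero Hermitian flat subbundle. After a
finite \'etale base change the $3$-torsion of $X'\to Y$ is constant.
After another one, by Theorem \ref{flat}, $Y$ is an abelian scheme over
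some $Z$ with $\dim Z<\dim Y$. By Liouville's theorem the period map of
$X'\to Y$ is constant on the fibres of $Y\to Z$. The monodromy along
these fibres is then finite and trivial modulo $3$, so it is trivial.
Hence $X'\to Y$ is the pull back of an abelian scheme over $Z$. This
makes $X'$ a fibre product of two abelian schemes over $Z$, contrary to
our choice.
\end{proof}

\section{Tangent bundles without flat subbundles}

In this section, still over $\CC$, we prove a negativity property of
the manifold $Y$ from Corollary \ref{minimal}. The proof follows the
strategy of \cite{HP}, where symmetric powers of the bundle are assumed
to be stable. We avoid this assumption by replacing the projectivized
bundle with the subbundle of closed holonomy orbits.

\begin{Proposition}\label{non-psef}
Let $Y$ be a non-uniruled complex projective manifold such that $T_Y$
has no non-zero Hermitian flat subbundles. Then $T_Y$ is a direct sum
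of vector bundles $V$ with the following property. There is a
subvariety $Z\subset\PP(V)$, smooth over $Y$, such that no fibre $Z_y$
lies in a hyperplane and $\cO_Z(1)$ is not pseudo-effective.
\end{Proposition}

\begin{proof}
Let us set $n=\dim Y$ and fix an ample divisor $A$. By Theorem
\ref{known} subsheaves of $T_Y$ have non-positive degree. A saturated
subsheaf of degree zero has $c_1\equiv0$, so it is a direct summand of
$T_Y$, and hence of any summand which contains it. Therefore $T_Y$ is a
direct sum of stable bundles with $c_1\equiv0$ and of a bundle $W$
which is zero or has $\mu_{\max}(W)<0$.

For $W$ we take $Z=\PP(W)$. Since $\mu_{\max}(S^iW)=i\mu_{\max}(W)$,
the bundle $S^iW\otimes\cO_Y(lA)$ has no sections when $l/i$ is small.
So $\cO_Z(1)$ is not pseudo-effective.

Now let $V$ be one of the stable summands. It is not Hermitian flat, so
$n\ge2$. Let $G$ be the group from Theorem \ref{holonomy}. We choose a
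closed $G$-orbit $O$ in $\PP^{r-1}$ and denote its dimension by $m$.
It does not lie in a hyperplane, since $G$ acts irreducibly. The
reduction of the structure group gives a subbundle $\rho:Z\to Y$ of
$\PP(V)$ with fibre $O$. For a curve $C$ as in Theorem \ref{holonomy}
the restriction $Z_C$ is a flat bundle with monodromy Zariski dense in
$G$. In particular, $Z_C$ and $Z$ are connected.

Let us set $M=\cO_Z(1)$. On $Z_C$ its class is represented by a
semipositive form $\eta$, which in flat local trivializations is the
Fubini--Study form of $O$. Hence
\begin{equation}\label{zero}
M^{m+1}\cdot Z_C=0.
\end{equation}

Suppose that $c_1(M)$ contains a closed positive current $T$. By Siu's
theorem the set $\Sigma$ of points where $T$ has positive Lelong number
is a countable union of subvarieties. By \cite{Dem} the degree of $M$
is non-negative on every curve not contained in $\Sigma$.

\begin{Lemma}
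Every subvariety contained in $\Sigma$ has image of codimension at
least two in $Y$.
\end{Lemma}

\begin{proof}
Otherwise $\Sigma$ meets $Z_C$ for every $C$. For almost all $C$ the
current $T$ restricts to a current $T_C$ on $Z_C$, and restriction does
not decrease Lelong numbers. So it is enough to show that all Lelong
numbers of $T_C$ vanish.

By (\ref{zero}) the positive measure $T_C\wedge\eta^m$ is zero. In a
flat trivialization, with coordinate $z$ on $C$, this says that the
coefficient of $dz\wedge d\bar z$ in $T_C$ vanishes. By positivity so
do all coefficients involving $dz$ or $d\bar z$. Being closed, $T_C$ is
then locally pulled back from $O$. For $\delta>0$ the locus where its
Lelong number is at least $\delta$ therefore corresponds to a proper
algebraic subset of $O$ invariant under the monodromy. Such a subset is
$G$-invariant, so it is empty.
\end{proof}

Let $S\subset Y$ be a very general complete intersection surface. By
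the lemma $\rho(\Sigma)\cap S$ is countable. Since $M$ is ample on the
fibres of $\rho$, it is nef on $Z_S$. So the divisor class
$\rho_*(M^{m+1})$ is nef on $S$. By (\ref{zero}) it has degree zero,
and thus it is numerically trivial on $S$.

Let $\Gamma\to S$ be a map from a smooth projective curve and let
$B\subset V_\Gamma$ be a line subbundle. As the fibres of $Z$ do not
lie in hyperplanes, $M\otimes\rho^*B^{-1}$ has a non-zero section on
some component $Z'$ of $Z_\Gamma$. Using nefness of $M$ we get
$$0=M^{m+1}\cdot Z_\Gamma\ge M^{m+1}\cdot Z'\ge M^m\cdot\rho^*B\cdot Z'.$$
So $\deg B\le0$. This shows that $V^*|_S$ is nef. Since $c_1(V)\equiv0$,
it is numerically flat, and $c_2(V)A^{n-2}=0$ by \cite[Corollary
1.19]{DPS}. A stable bundle with these Chern classes is Hermitian flat
(see \cite[Theorem 5.1]{MR}), which contradicts our assumption.
\end{proof}

\section{Reduction modulo $p$}

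In this section we restate Proposition \ref{non-psef} in terms of
curves and spread it out.

\begin{Definition}
Let $A$ be an ample divisor on a smooth projective variety $X$ and let
$\varepsilon>0$. A vector bundle $V$ on $X$ is
\emph{$(\varepsilon,A)$-negative} if the following holds for all points
$x$ of some dense open subset. For every non-zero $v\in V(x)$ there
exist a non-constant map $\gamma:(C,z)\to(X,x)$ from a pointed smooth
projective curve and a homomorphism $\gamma^*V\to M$ to a line bundle,
such that $v$ has non-zero image in $M(z)$ and
$$\deg M\le-\varepsilon\deg\gamma^*A.$$
\end{Definition}

This property is preserved by direct sums. It is also preserved, with
the same $\varepsilon$, when $V$ and $A$ are pulled back to a finite
\'etale cover.

\begin{Proposition}\label{spread}
For all $n$ and $d$ there is a number $p_0(n,d)$ with the following
property. Let $X$ be a smooth non-uniruled subvariety of a projective
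space, of dimension $n$ and degree $d$, in characteristic
$p>p_0(n,d)$. Then there exist a finite \'etale cover $X'\to X$, a
structure of abelian scheme $\pi:X'\to Y$ over a smooth projective
variety, ample divisors $A$ on $X'$ and $A_Y$ on $Y$, a positive
integer $c$ and a number $\varepsilon>0$ such that
\begin{enumerate}
\item $\pi^*T_Y$ is $(\varepsilon,A)$-negative and $T_Y$ is
$(\varepsilon,A_Y)$-negative,
\item $T_{X'}(cA)$ and $T_Y(cA_Y)$ are globally generated,
\item $c/\varepsilon<p$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Smooth projective varieties of dimension $n$ and degree $d$, in all
characteristics, are geometric fibres of one smooth projective family
over a scheme $S$ of finite type over $\ZZ$ (see \cite[Corollaire
6.11]{Kl}). By noetherian induction it suffices to assume that $S$ is
integral and to find a bound which works over a non-empty open subset.
If the function field of $S$ has characteristic $p$, we exclude this
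prime. Otherwise we embed it in $\CC$ and consider the fibre $X_\CC$.
If $X_\CC$ is uniruled then so are the fibres over an open subset. So
we can assume that it is not uniruled.

Let $\pi:X'_\CC\to Y_\CC$ be given by Corollary \ref{minimal}. We
choose $A$, $A_Y$ and $c$ satisfying 2. Let $V$ be a summand of
$T_{Y_\CC}$ of rank $r$ and let $Z\subset\PP(V)$ be as in Proposition
\ref{non-psef}. By \cite{BDPP} there are a smooth projective family of
connected curves $\cC\to T$ over a variety and a dominant morphism
$\cC\to Z$ such that the pull back $M$ of $\cO_Z(1)$ has negative
degree on these curves. Let $\gamma:\cC\to Y_\CC$ be the composite. It
does not contract the curves, because $\cO_Z(1)$ is relatively ample.
We have a homomorphism $\gamma^*V\to M$. Since the fibres of $Z$ do not
lie in hyperplanes, over a general point $y$ there are points
$z_1,\dots,z_r\in\cC$ at which $\gamma$ is smooth and for which
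$$V(y)\to M(z_1)\oplus\dots\oplus M(z_r)$$
is an isomorphism. The pull back of $\cO_Z(1)$ to
$Z\times_{Y_\CC}X'_\CC$ is not pseudo-effective either, so we can make
the same choices for $\pi^*V$. We take $\varepsilon$ small enough for
the required inequality between degrees to hold in each of these
finitely many families.

All these data, including the points $z_i$, spread out over a finitely
generated subring $R\subset\CC$ with $\Spec R$ dominating $S$. After
localizing $R$, the listed properties hold in every geometric fibre. In
such a fibre the tuples $(z_1,\dots,z_r)$ as above form a non-empty
scheme which is smooth over $Y$. So they exist over all points of a
dense open subset, and $V$ is $(\varepsilon,A_Y)$-negative. The same
argument applies to $\pi^*V$, which proves 1.

The image of $\Spec R$ contains a non-empty open subset of $S$, and
every geometric point of this subset lifts to $\Spec R$. Finally, $c$
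and $\varepsilon$ do not depend on the point, so 3 holds for large $p$.
\end{proof}

\section{Structure theorem for polarized endomorphisms}

In this section $k$ has characteristic $p>0$. We begin with an estimate
which holds for every $p$.

Let $\varphi:X\to Y$ be a surjective morphism of smooth varieties with
$\dim Y>0$. There is a largest integer $e$ such that
$\varphi^*k(Y)\subset k(X)^{p^e}$. We denote it by $e(\varphi)$. Since
$X$ is normal, extracting $p^e$-th roots gives a morphism of schemes
$h:X\to Y$ such that
$$\varphi=h\circ F^{e}\qquad\hbox{and}\qquad dh\ne0.$$

\begin{Lemma}\label{estimate}
Let $\pi:X\to Y$ be a surjective morphism of smooth projective
varieties with $\dim Y>0$. Assume that $\pi^*T_Y$ is
$(\varepsilon,A)$-negative and that $T_X(cA)$ is globally generated.
Then for every finite endomorphism $\psi$ of $X$ there is a curve
$\Gamma\subset X$ such that
$$\varepsilon\,\psi^*A\cdot\Gamma\le c\,p^{e(\pi\psi)}A\cdot\Gamma.$$
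\end{Lemma}

\begin{proof}
Let us write $\pi\psi=h\circ F^e$ as above. The map $dh:T_X\to h^*T_Y$
is non-zero, so $(h^*T_Y)(cA)$ has a non-zero section. Pulling it back
by $F^e$ we get a non-zero section $s$ of $(\psi^*\pi^*T_Y)(cp^eA)$.

For a general point $w\in X$ the value $s(w)$ gives, up to a scalar, a
non-zero vector in the fibre of $\pi^*T_Y$ at $\psi(w)$. Let
$\gamma:(C,z)\to(X,\psi(w))$ and $M$ be associated to this vector. The
map $\psi$ is finite and flat, so its base change by $\gamma$ is finite
and flat over $C$. Let $C'$ be the normalization of a component of this
fibre product passing through $(w,z)$. On $C'$ the section $s$ induces
a non-zero section of the pull back of $M$ twisted by $cp^eA$. Hence
$$c\,p^eA\cdot C'\ge-\deg_{C'}M\ge\varepsilon\,\psi^*A\cdot C',$$
and we take for $\Gamma$ the image of $C'$.
\end{proof}

\begin{Theorem}\label{main}
Let $X$ be a smooth non-uniruled subvariety of a projective space, of
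dimension $n$ and degree $d$, over an algebraically closed field $k$ of
characteristic $p>p_0(n,d)$. Let $f$ be an endomorphism of $X$ such
that $f^*H\equiv qH$ for some ample divisor $H$ and some integer $q>1$.
Then there exist
\begin{enumerate}
\item a finite \'etale cover $\tilde X\to X$ and a lift $\tilde f$ of
$f$ to $\tilde X$,
\item a smooth projective variety $Y=Y_0\otimes_{\FF_Q}k$ defined over
a finite field,
\item a smooth morphism $\pi:\tilde X\to Y$ whose fibres are abelian
varieties,
\end{enumerate}
such that $\pi\circ\tilde f^{\,l}=\Fr_Q\circ\pi$ for some $l\ge1$. If
$\dim Y>0$ then $Q=q^l$.
\end{Theorem}

Both $Y$ and the fibres are allowed to be points. The divisor $H$ need
not be related to the embedding of $X$.

\begin{proof}
Let us take $X'\to Y$ from Proposition \ref{spread}, and let $\delta$
be the degree of $X'\to X$. The group $\pi_1(X)$ is topologically
finitely generated. So the intersection of the kernels of all its
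continuous homomorphisms to the symmetric group $S_\delta$ is an open
normal subgroup. This subgroup is preserved by all continuous
endomorphisms. Therefore $f$ lifts to the corresponding cover
$\tilde X$, which dominates $X'$.

In the Stein factorization $\tilde X\to\tilde Y\to Y$ the second map is
\'etale. The first one is smooth, and its fibres are connected \'etale
covers of abelian varieties, so they are abelian varieties. Properties
1--3 of Proposition \ref{spread} pass to $\tilde X\to\tilde Y$ with the
same $c$ and $\varepsilon$. From now on we drop the tildes and keep the
names of the divisors for their pull backs. We can assume that
$\dim Y>0$.

\medskip

First we prove that an iterate of $f$ descends to $Y$. For $m\ge1$ let
us write $\pi f^m=h_m\circ F^{e_m}$ with $e_m=e(\pi f^m)$. We choose
$\alpha,\beta>0$ such that $A-\alpha H$ and $\beta H-A$ are ample.
Lemma \ref{estimate} applied to $f^m$ gives
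\begin{equation}\label{bound}
\frac{q^m}{p^{e_m}}\le\frac{c\beta}{\varepsilon\alpha}
\qquad\hbox{for all }m.
\end{equation}
Let us set $D=\pi^*A_Y$ and $D_m=h_m^*A_Y$. Then $D_m$ is an integral
nef class and $p^{e_m}D_m\equiv(f^m)^*D$. Since $\deg f=q^n$, the
projection formula gives
$$D_mH^{n-1}=\frac{q^m}{p^{e_m}}\,DH^{n-1}.$$
By (\ref{bound}) these positive numbers are bounded. There are only
finitely many integral nef classes of bounded degree, so
$D_m\equiv D_{m+l}$ for some $m,l\ge1$. Comparing degrees we see that
$Q=q^l$ equals $p^{e_{m+l}-e_m}$. As $(f^m)^*$ is injective on
numerical classes, we also get
$$(f^l)^*D\equiv QD.$$
Hence $\pi f^l$ contracts all curves in the fibres of $\pi$. Since
$\pi_*\cO_X=\cO_Y$, there is an endomorphism $f_Y$ of $Y$ with
$\pi f^l=f_Y\pi$. It satisfies $f_Y^*A_Y\equiv QA_Y$.

\medskip

It remains to identify $f_Y$. Let us write $f_Y=g\circ F^e$ with
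$e=e(f_Y)$. Then $(Q/p^e)^{\dim Y}=\deg g\ge1$. On the other hand,
Lemma \ref{estimate} applied to the identity of $Y$ and to $\psi=f_Y$
gives
$$\frac{Q}{p^e}\le\frac c\varepsilon<p.$$
Since $Q$ is a power of $p$, we get $Q=p^e$. By Lemma \ref{descent} the
variety $Y$ has a model over $\FF_Q$ for which $f_Y=\Fr_Q$.
\end{proof}

\begin{Corollary}
Let $X$ be a smooth non-uniruled projective variety of dimension $n$
and degree $d$ in characteristic $p>p_0(n,d)$. Assume that $X$ is of
general type, or that one of its Chern numbers is non-zero, or that its
\'etale fundamental group is finite. Then every polarized endomorphism
of $X$ has an iterate which is the Frobenius map of a model of $X$ over
a finite field. In particular, $X$ has a polarized endomorphism if and
only if it is defined over a finite field.
\end{Corollary}

\begin{proof}
Suppose that the abelian scheme $X'\to Y$ in the above proof has
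positive relative dimension. All Chern classes of $X'$ are pulled back
from $Y$, so its Chern numbers vanish and $K_{X'}$ is not big.
Moreover, multiplications by integers prime to $p$ are \'etale covers
of $X'$ of unbounded degree. This contradicts each of the three
assumptions.

Therefore $\pi$ is an isomorphism and $\tilde f^{\,l}=\Fr_Q$. Since
$k(\tilde X)$ is separable over $k(X)$, we have
$$(f^l)^*k(X)\subset k(X)\cap k(\tilde X)^Q=k(X)^Q.$$
Now we apply Lemma \ref{descent} to $f^l$.
\end{proof}

\section{Examples}

The first example shows that Theorem \ref{main} needs an assumption on
the characteristic which depends on more than the dimension.

\begin{Example}
Let $p$ be any prime and let $Q=p^{2r}$ with $r$ sufficiently
divisible. Over $\FF_Q$ we choose an ordinary elliptic curve $E$
containing $\mu_p$, a smooth projective curve $B$ of genus at least
two, an ample line bundle $L$ on $B$ and a section $s$ of $L^p$ with
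simple zeros. Let $C\to B$ be the cover $t^p=s$ and let
$X=(E\times C)/\mu_p$, for the antidiagonal action.

The map $E\to E'=E/\mu_p$ is locally given by $w^p=u$, where $u$ is a
unit and $du$ has no zeros. So $X\to E'\times B$ is locally given by
$y^p=us$. Since $d(us)$ has no zeros, $X$ is smooth. It is not
uniruled, being finite over $E'\times B$. The map $[p^r]\times\Fr_Q$
induces an endomorphism $f$ of $X$. It is polarized by the pull back of
a product polarization on $E'\times B$, and its separable degree is
$p^r$.

Suppose that $\pi:\tilde X\to Y$ is as in Theorem \ref{main}. Then $Y$
is not a surface, as $f$ is not purely inseparable. It is not a point,
as $\tilde X$ maps onto $B$. So $\pi$ is a smooth elliptic fibration,
and it must be the Stein factorization of $\tilde X\to B$. But the
reduced fibre of $X$ over a zero of $s$ is a copy of $E'$ whose normal
bundle has order $p$. Such a line bundle stays non-trivial on all
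finite \'etale covers of $E'$. Hence $\pi$ has a multiple fibre, a
contradiction.
\end{Example}

The second example shows that the fibration in Theorem \ref{main}
cannot be replaced by a product.

\begin{Example}
Let $K$ be a quartic CM field. We take a compact unitary Shimura curve
for $K$ with signatures $(1,1)$ and $(2,0)$ and with large level. We
reduce it at a large prime $p$ which splits completely in $K$. This
gives an abelian scheme $X\to Y$ over a projective curve of genus at
least two, defined over some $\FF_Q$. It has an action of $\cO_K$ and a
symmetric, rigidified, relatively ample line bundle $\theta$ whose
Rosati involution induces complex conjugation. The geometric
$\ell$-adic monodromy has no non-zero invariants on any finite cover of
$Y$.

One of the embeddings of $K$ does not occur in $\Lie(X/Y)$. If
$\mathfrak p$ is the corresponding prime over $p$, then
$X[\mathfrak p^\infty]$ is \'etale and $X[\bar{\mathfrak p}^\infty]$ is
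of multiplicative type. Let $\alpha$ generate a positive power of
$\mathfrak p$. After enlarging $Q$, the map $\Fr_Q$ kills
$X[\bar\alpha]$, so there is an endomorphism $f$ of the variety $X$
with
$$f\circ\bar\alpha=\Fr_Q\circ\alpha.$$
Since $\alpha^*\theta\equiv\bar\alpha^*\theta$, we have
$f^*\theta\equiv Q\theta$. The class of a fibre is also multiplied by
$Q$, so $f$ is polarized. It is not purely inseparable, because it
kills $X[\alpha]$.

Suppose that a finite cover of $X$ is a product $P\times Y'$ with $P$
an abelian variety, and that an iterate of $f$ lifts to a map inducing
a Frobenius map on $Y'$. The copies of $P$ map finitely into the fibres
of $X\to Y$, so the property of the monodromy forces $P=0$. Then $f$ is
purely inseparable, a contradiction.
\end{Example}

\end{document}
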